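\documentclass[a4paper,twoside,10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{hypotheses}[theorem]{Hypotheses}

\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\series}[1]{\langle\langle#1\rangle\rangle}
\newcommand{\cg}[1]{[[#1]]}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\irk}{irk}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cd}{cd}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

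\begin{document}

\title{One-relator quotients of power-series rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a pro-$p$ group with finitely many generators and one defining
relator~$r\ne1$. The completed group algebra $\mathbb{F}_p\cg{G}$ is then a
non-commutative power-series ring with one relation imposed. We study such rings,
both when the relation comes from a group and when it does not.

We prove that if every non-trivial closed subgroup of $G$ maps onto $\Z_p$, then
$G$ is coherent and $\mathbb{F}_p\cg{G}$ is a coherent Sylvester domain, and so
embeds in a skew field. These are pro-$p$ counterparts of theorems of
Jaikin-Zapirain and Linton and of Lewin and Lewin. The hypothesis fails only when
$r=s^qc$, where $q>1$ is a power of $p$ and $c$ lies in the commutator subgroup of
the normal closure of $s$.

We prove also that if $r$ lies in the $n$th derived subgroup of the free pro-$p$
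group, $n\ge1$, and is not a $p$th power modulo the next one, then $G$ is virtually
free-by-$\Z_p$. Hence, for all but finitely many $p$, the pro-$p$ completion of a
given discrete one-relator group is free or virtually free-by-$\Z_p$.

Without the group, nothing of the kind is true. We construct one series~$f$ such
that, for each field $k$, the quotient of $k\series{a,b}$ by the closed ideal
generated by $f$ contains every finitely generated, complete, local $k$-algebra.
\end{abstract}

\section{Summary of the results}\label{sec:res}

A prime $p$ is fixed for the whole article, and $k$ denotes $\mathbb{F}_p$ unless
we say otherwise. Subgroups of pro-$p$ groups are closed, homomorphisms are
continuous, and generation is topological. A group is \textit{coherent} if its
finitely generated subgroups are finitely presented. Other terms are defined where
they are first needed. Our main setting is the following.

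\begin{hypotheses}\label{hyp:main}
Let $F$ be the free pro-$p$ group on $X=\{x_1,\dots,x_d\}$, let $r\in F$ with
$r\ne1$, and let $R$ be the normal closure of $r$ in $F$. Set
$G:=\gen{X\mid r}=F/R$ and $A:=k\cg{G}$.
\end{hypotheses}

The group ring of a free group embeds in a power-series ring, by a theorem of
R.\,H.\,Fox~\cite{Fox}. P.\,Ara and W.\,Dicks~\cite{AD} gave a short proof, and
examined which ring coproducts embed in the same way. Fox's embedding extends to an
isomorphism between $k\cg{F}$ and the power-series ring in the non-commuting
variables $x_i-1$; see~\cite{Lazard}. Thus $A$ is what one obtains by imposing a
single relation on a power-series ring. The question considered here is how much
freeness survives one relation.

For discrete groups, a great deal survives. A torsion-free one-relator group has
cohomological dimension at most two, by R.\,C.\,Lyndon~\cite{Lyndon}, and its group
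algebras embed in skew fields, by J.\,Lewin and T.\,Lewin~\cite{LL}.
A.\,Jaikin-Zapirain and M.\,Linton~\cite{JL} proved Baumslag's conjecture that
one-relator groups are coherent, and showed that their group algebras in
characteristic zero are coherent too. D.\,Kielak and Linton~\cite{KL} proved that
one-relator groups with torsion are virtually free-by-cyclic.

A pro-$p$ relator is an infinite word, so induction on its length is not available.
Most earlier work concerns the question of J.-P.\,Serre~\cite{Serre} of when
$\cd G\le2$. J.\,Labute~\cite{Labute} and J.\,G\"artner~\cite{Gaertner} gave
sufficient conditions. N.\,S.\,Romanovskii~\cite{Rom} showed that $\cd G\le2$ if
$r$ is not a $p$th power in its factor of the derived series of $F$.
D.\,Gildenhuys~\cite{Gild} showed that $G$ can have torsion when $r$ is not a $p$th
power, and asked whether $\cd G>2$ forces $R$ to be the normal closure of a $p$th
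power. The result closest to ours is that of Jaikin-Zapirain and
H.\,Souza~\cite{JS}, recalled as Theorem~\ref{thm:JS} below, which concerns
torsion-free, virtually free-by-$\Z_p$ groups.

\medskip

In Section~\ref{sec:back}, we review the Fox calculus and the rank of a matrix over
a completed group algebra.

\medskip

In Section~\ref{sec:full}, in Theorem~\ref{thm:full}, we show that if the Fox
Jacobian of a finite pro-$p$ presentation has full rank, then the group is coherent
and its completed group algebra is a coherent Sylvester domain. Any finite number of
relators is allowed.

\medskip

Borrowing a term of G.\,Higman~\cite{Higman}, we call a pro-$p$ group
\textit{indicable throughout} if each of its non-trivial subgroups maps onto $\Z_p$.
In Section~\ref{sec:ind}, we show that every non-zero element of the completed group
algebra of such a group has rank one.

\medskip

In Section~\ref{sec:one}, we prove the next two theorems.

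\begin{theorem}\label{thm:main}
If {\normalfont Hypotheses~\ref{hyp:main}} hold, then exactly one of the following
occurs.
\begin{enumerate}[{\rm (i)}]
\item\label{it:good} $G$ is indicable throughout. In this case, $\cd G\le2$, each
non-trivial, finitely generated subgroup of $G$ has a finite presentation with fewer
relators than generators, and $A$ is a left and right coherent Sylvester domain. In
particular, $G$ is coherent and $A$ has a universal skew field of fractions.
\item\label{it:bad} There exist $s\in F$ and a power $q>1$ of $p$ such that
$r\in s^q[S,S]$, where $S$ is the normal closure of $s$ in $F$. In this case, $s$ can
be chosen so that $\gen{X\mid s}$ is indicable throughout.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:fibre}
Suppose that {\normalfont Hypotheses~\ref{hyp:main}} hold and that, for some
$n\ge1$, $r$ lies in the derived subgroup $F^{(n)}$ and is not a $p$th power modulo
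$F^{(n+1)}$. Then some open subgroup of $G$ maps onto $\Z_p$ with free kernel.
Moreover, every matrix over $A$ has rank equal to its inner rank. Thus all ranks are
integers, that is, $G$ satisfies the pro-$p$ Atiyah conjecture.
\end{theorem}

Corollary~\ref{cor:discrete} applies Theorem~\ref{thm:fibre} to pro-$p$ completions of
discrete one-relator groups. Example~\ref{ex:BG} shows that case~\eqref{it:good}
contains groups which are not virtually free-by-$\Z_p$, and so are not covered
by~\cite{JS}.

We do not settle case~\eqref{it:bad}. Proposition~\ref{prop:power} gives coherence
when $r=s^q$ and $\gen{X\mid s}$ is indicable throughout. For general relators of
type~\eqref{it:bad}, we leave open both coherence and the question of Serre and
Gildenhuys.

\medskip

Section~\ref{sec:ex} concerns relations that do not come from groups. One-relator
quotients of free algebras were studied by Dicks~\cite{Dicks}. For power-series
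rings, the following shows that one relation is as bad as any number of them.

\begin{theorem}\label{thm:wild}
There exists $f\in\Z\series{a,b}$ such that, for each field $k$, the quotient of
$k\series{a,b}$ by the closed ideal generated by $f$ contains a copy of every
finitely generated, complete, local $k$-algebra. There also exists
$f'\in\Z\series{a,b}$ for which the corresponding quotient is never right coherent.
\end{theorem}

\section{Review of the Fox calculus and of rank}\label{sec:back}

Everything in this section is known.

\begin{notation}\label{not:hom}
Let $G$ be a finitely generated pro-$p$ group, and let $A:=k\cg{G}$. Modules are
profinite, and $\Tor$ is derived from the completed tensor product over~$A$. We use
the following facts freely; see~\cite{Brumer} and~\cite{RZ}.

The global dimension of $A$ is $\cd G$. Each projective $A$-module is a direct product
of copies of $A$. The functors $\Tor_i$ commute with inverse limits. For each subgroup
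$H$ of $G$,
$$H_2(H,k)\simeq\Tor_2(k,k\cg{G/H})\simeq\Tor_2(k\cg{H\backslash G},k).$$
If this space is zero, then $H$ is free. If $H$ is finitely generated, then the
dimension of this space is the least number of relators needed on a minimal
generating set of $H$. Subgroups of free pro-$p$ groups are free. Torsion-free abelian
pro-$p$ groups are direct products of copies of $\Z_p$.
\end{notation}

\begin{notation}\label{not:fox}
Let $F$ be the free pro-$p$ group on $x_1,\dots,x_d$. Let
$\partial\colon F\to\Z_p\cg{F}^d$ be the Fox derivation; thus
$\partial(uv)=\partial u+u\,\partial v$, and the $\partial x_i$ form the standard
basis. We also write $\partial u$ for its image over any quotient ring of
$\Z_p\cg F$.

If $S$ is a normal subgroup of $F$ and $Q:=F/S$, then there is an exact sequence of
left $\Z_p\cg{Q}$-modules
\begin{equation}\label{eq:fox}
0\to S/[S,S]\xrightarrow{\ \partial\ }\Z_p\cg{Q}^d\to\Z_p\cg{Q}\to\Z_p\to0;
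\end{equation}
see~\cite[Section~5]{Brumer}. All its terms are torsion-free, so it stays exact modulo
$p$. In particular, $\partial$ embeds $S/S^p[S,S]$ in $k\cg{Q}^d$.
\end{notation}

\begin{definitions}\label{defs:rank}
Let $G$ be a finitely generated pro-$p$ group, and let $Y$ be an $m\times n$ matrix over
$A:=k\cg G$.

(1) For a right $A$-module $V$, let $Y_V\colon V^m\to V^n$ denote right multiplication
by~$Y$. For an open normal subgroup $U$ of $G$, set
$$\rk_{G/U}Y:=\frac{\operatorname{rank}_k Y_{k[G/U]}}{[G:U]}.$$
If $U'\le U$, then a composition series of $k[U/U']$ induces a series of right
submodules of $k[G/U']$ with every factor isomorphic to $k[G/U]$. Hence
$\rk_{G/U'}Y\ge\rk_{G/U}Y$. The \textit{rank} of $Y$ is
$\rk_GY:=\sup_U\rk_{G/U}Y=\lim_U\rk_{G/U}Y$.

The following properties are read off from the finite quotients. If $Y\ne0$, then
$\rk_GY>0$. If $YZ=0$, then $\rk_GY+\rk_GZ\le n$. The rank does not increase on passing
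to a submatrix of $Y$ or to a quotient group of $G$. Finally, $\rk_GY^*=\rk_GY$, where
$Y^*$ is obtained by transposing $Y$ and applying $g\mapsto g^{-1}$.

(2) The \textit{Jacobian} of a presentation $G=\gen{x_1,\dots,x_d\mid r_1,\dots,r_m}$ is
the matrix $J$ over $A$ with rows $\partial r_1,\dots,\partial r_m$. We say that the
presentation has \textit{full rank} if $\rk_GJ=m$. By~\eqref{eq:fox}, there is always an
exact sequence
\begin{equation}\label{eq:res}
A^m\xrightarrow{\ J\ }A^d\to A\to k\to0.
\end{equation}

(3) Over any ring, the \textit{inner rank} $\irk Y$ is the least $t$ for which $Y$ is the
product of an $m\times t$ matrix and a $t\times n$ matrix. A non-zero ring is a
\textit{Sylvester domain} if $\irk Y+\irk Z\le n$ whenever $YZ=0$ and $Y$ has $n$ columns.
Such a ring embeds in a universal skew field of fractions, by Dicks and
E.\,D.\,Sontag~\cite{DS}. A ring is \textit{left coherent} if its finitely generated left
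ideals are finitely presented.
\end{definitions}

The following is~\cite[Theorem~1.1]{JS}. We use it only for the assertion about ranks in
Theorem~\ref{thm:fibre}.

\begin{theorem}\label{thm:JS} {\normalfont (Jaikin-Zapirain and Souza, 2024)}
Let $G$ be a finitely generated, torsion-free pro-$p$ group having an open
free-by-$\Z_p$ subgroup. Then $k\cg G$ is a Sylvester domain, and its inner rank equals
$\rk_G$. \hfill\qed
\end{theorem}

\section{If the Jacobian has full rank, then $G$ is coherent}\label{sec:full}

The plan of deducing coherence from the vanishing of a second $L^2$-Betti number is due to
Jaikin-Zapirain and Linton~\cite{JL}. They, like~\cite{JS}, start from an embedding in a
skew field. Here we work only with finite modules, and the skew field appears as a
consequence.

\begin{proposition}\label{prop:ann}
Suppose that the pro-$p$ group $G$ has a finite presentation of full rank, and let
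$A:=k\cg G$. Then $\cd G\le2$. Moreover, for each $n\times l$ matrix $Y$ over $A$, there
exist $t\le n$ and a $t\times n$ matrix $Z$ with $\rk_GZ=t$ whose rows form a basis of the
left $A$-module $\Ker Y_A$.
\end{proposition}

\begin{proof}
Let $J$ be the $m\times d$ Jacobian. If $\lambda\in A^m$ and $\lambda J=0$, then
$\rk_G\lambda\le m-\rk_GJ=0$, and so $\lambda=0$. Thus~\eqref{eq:res} is a free resolution
of length at most two. Hence $\cd G\le2$, and $\Tor_2(V,k)=\Ker J_V$ for each right
module~$V$.

Let $M:=A^l/A^nY$. Since $A$ has global dimension at most two, $\Ker Y_A$ is projective, and
we identify it with a product $A^I$. Consider any finite subset $I_0$ of $I$, with $t$
elements say. Let $Z$ be the $t\times n$ matrix whose rows are the corresponding basis
elements. It suffices to prove that $\rk_GZ=t$. For then $t\le n$, so $I$ is finite, and we
may take $I_0=I$.

For each finite right $A$-module $V$, there is a natural inclusion
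$$\Ker Z_V\subseteq\Ker(V^I\to V^n)=\Tor_2(V,M).$$
Now $\Ker Z_k$ is finite, and $\Tor_2(k,M)$ is the inverse limit of the $\Tor_2(k,L)$ as $L$
ranges over the finite quotients of $M$. We may therefore fix a finite quotient $L$ for which
the natural map
$$\theta_V\colon\Ker Z_V\to\Tor_2(V,L)$$
is injective when $V=k$.

We claim that $\theta_V$ is injective for every finite $V$. The only simple module is $k$. By
induction on length, we may thus suppose that $0\to V'\to V\to V''\to0$ is exact and that
$\theta_{V'}$ and $\theta_{V''}$ are injective. Let $v\in\Ker\theta_V$. The image of $v$ in
$\Ker Z_{V''}$ is killed by $\theta_{V''}$, and so is zero. Hence $v\in\Ker Z_{V'}$. Since
$\Tor_3(V'',L)=0$, the map $\Tor_2(V',L)\to\Tor_2(V,L)$ is injective. Hence
$\theta_{V'}(v)=0$, and $v=0$. This proves the claim.

On using a composition series of $L$, we now find that
$$\dim\Ker Z_V\le\dim\Tor_2(V,L)\le\dim L\cdot\dim\Tor_2(V,k)=\dim L\cdot\dim\Ker J_V.$$
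Take $V=k[G/U]$, divide by $[G:U]$, and pass to the limit. Since $L$ does not depend on $U$,
we obtain $t-\rk_GZ\le\dim L\cdot(m-\rk_GJ)=0$.
\end{proof}

\begin{theorem}\label{thm:full}
If the pro-$p$ group $G$ has a finite presentation of full rank, then the following hold.
\begin{enumerate}[{\rm (i)}]
\item $A:=k\cg G$ is a left and right coherent Sylvester domain.
\item Each non-trivial, finitely generated subgroup of $G$ has a finite presentation with
fewer relators than generators.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) On applying $*$, we see that Proposition~\ref{prop:ann} also holds for right
annihilators. Coherence on both sides follows.

Suppose that $YZ=0$, where $Y$ has $n$ columns. Let the rows of $Y'$ be a basis of the left
annihilator of $Z$. Let the columns of $Z'$ be a basis of the right annihilator of $Y'$. Choose
both as in Proposition~\ref{prop:ann}, so that $Y'$ has $\rk_GY'$ rows and $Z'$ has $\rk_GZ'$
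columns. Now $Y$ is a left multiple of $Y'$, and $Z$ is a right multiple of $Z'$. Since
$Y'Z'=0$, we have $\irk Y+\irk Z\le\rk_GY'+\rk_GZ'\le n$.

(ii) Let $h_1,\dots,h_n$ be a minimal generating set of a subgroup $H\ne1$. Let $Y$ be the
column with entries $h_i-1$, so that $A/A^nY=k\cg{G/H}$. With $Z$ and $t$ as in
Proposition~\ref{prop:ann}, we have $H_2(H,k)\simeq\Ker Z_k$, which has dimension at most $t$.
Since $ZY=0$ and $Y\ne0$, we have $t=\rk_GZ\le n-\rk_GY<n$.
\end{proof}

\section{Groups that are indicable throughout}\label{sec:ind}

The next result plays the role of Higman's theorem~\cite{Higman} on zero-divisors. Its proof
is a count of standard monomials.

\begin{lemma}\label{lem:ext}
Let $Q$ be a finitely generated pro-$p$ group, and let $N$ be a torsion-free, abelian, normal
subgroup of $Q$. If each non-zero element of $k\cg{Q/N}$ has rank one, then so does each
non-zero element of $k\cg Q$.
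\end{lemma}

\begin{proof}
Choose a finite or infinite chain $N=N_1>N_2>\cdots$ of normal subgroups of~$Q$, each of index
$p$ in the preceding one, with intersection $N^p$. Using a continuous section of $N\to N/N^p$,
choose $b_i\in N_i-N_{i+1}$, tending to $1$ if the chain is infinite. The $b_i$ form a
topological $\Z_p$-basis of $N$. Hence $k\cg N$ consists of all formal $k$-linear combinations
of the monomials $\xi^\alpha$ in the commuting variables $\xi_i:=b_i-1$.

We order the monomials first by degree, and then by the exponent of the last variable in which
they differ. This is a well-ordering that respects multiplication. The \textit{leading
monomial} of a non-zero series is the least monomial in its support. Let $\mathfrak a_\alpha$
and $\mathfrak a_\alpha^+$ be the ideals of series supported on monomials $\ge\xi^\alpha$ and
$>\xi^\alpha$, respectively. If $v\in N_i-N_{i+1}$, then $v-1$ has leading monomial $\xi_i$, and
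so $v^{p^e}-1$ has leading monomial $\xi_i^{p^e}$. Since $Q$ acts trivially on each
$N_i/N_{i+1}$,
\begin{equation}\label{eq:conj}
h\xi^\alpha h^{-1}\in\xi^\alpha+\mathfrak a_\alpha^+\quad\text{for all }h\in Q.
\end{equation}

Let $U$ be an open normal subgroup of $Q$, and set $B:=NU/U$. Let $e_i$ be the least $e\ge0$
such that $U$ meets $N_i^{p^e}-N_{i+1}^{p^e}$. These sets are compact and do not contain~$1$, so
each $e_i$ tends to infinity as $U$ shrinks. The subgroups $N_i^{p^e}$, ordered first by $e$ and
then by $i$, form a well-ordered descending chain. It has factors of order~$p$, it is continuous
at limits, and its intersection is trivial. Its image in $B$ drops at $(e,i)$ precisely when
$e<e_i$, and, by compactness, does not drop at limits. Therefore $|B|=\prod_ip^{e_i}$.

Let bars denote images in $k[B]$, and let
$\Sigma:=\{\alpha:\alpha_i<p^{e_i}\text{ for all }i\}$. Each factor
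$\overline{\mathfrak a}_\alpha/\overline{\mathfrak a}{}_\alpha^+$ has dimension at most one, and,
by compactness again, these dimensions add up to $|B|=|\Sigma|$. If $\alpha\notin\Sigma$, then
$\xi^\alpha$ is the leading monomial of a multiple of $u-1$ for some $u\in N\cap U$, and the
factor is zero. Hence the factor has dimension one for every $\alpha\in\Sigma$. Since
$E:=k[Q/U]$ is free over $k[B]$, left multiplication by $\xi^\alpha$ induces a bijection
\begin{equation}\label{eq:factor}
k[Q/NU]\to\overline{\mathfrak a}_\alpha E\,/\,\overline{\mathfrak a}{}_\alpha^+E
\quad\text{for each }\alpha\in\Sigma.
\end{equation}

Now let $f$ be a non-zero element of $k\cg Q$. A continuous section of $Q\to Q/N$ gives a unique
expansion $f=\sum_\alpha\xi^\alpha g_\alpha$ with each $g_\alpha\in k\cg{Q/N}$. Let $\xi^\gamma$
be the least monomial with $g_\gamma\ne0$; it does not depend on $U$. Suppose that
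$\alpha+\gamma\in\Sigma$. By~\eqref{eq:conj}, right multiplication by $f$ maps the $\alpha$-factor
in~\eqref{eq:factor} to the $(\alpha+\gamma)$-factor, and acts as right multiplication by
$g_\gamma$. On summing the ranks of these maps, we find, for all sufficiently small $U$, that
$$\rk_{Q/U}f\ \ge\ \rk_{Q/NU}(g_\gamma)\cdot\prod_i(1-\gamma_ip^{-e_i}).$$
Only finitely many $\gamma_i$ are non-zero, so the right-hand side tends to $1$.
\end{proof}

\begin{notation}\label{not:rad}
For a pro-$p$ group $Q$, define normal subgroups $Q_\nu$ by transfinite recursion. Let $Q_0:=Q$,
let $Q_{\nu+1}$ be the intersection of the kernels of all the homomorphisms $Q_\nu\to\Z_p$, and
take intersections at limit ordinals. The chain becomes constant, at $Q_\infty$ say. Then
$Q_\infty$ has no non-trivial, torsion-free, abelian quotient.

If a subgroup $H$ does not lie in $Q_\infty$, then the least $\nu$ with $H\not\le Q_\nu$ is a
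successor, and so $H$ maps onto $\Z_p$. Hence $Q$ is indicable throughout if and only if
$Q_\infty=1$. In particular, $Q/Q_\infty$ is always indicable throughout.
\end{notation}

\begin{proposition}\label{prop:rankone}
If a finitely generated pro-$p$ group $Q$ is indicable throughout, then each non-zero element of
$k\cg Q$ has rank one.
\end{proposition}

\begin{proof}
We prove the conclusion for each $Q/Q_\nu$ by induction, the case $\nu=0$ being trivial. Since
$Q_\nu/Q_{\nu+1}$ is torsion-free and abelian, Lemma~\ref{lem:ext} gives the successor step. If
$\nu$ is a limit, then a non-zero element of $k\cg{Q/Q_\nu}$ has non-zero image in
$k\cg{Q/Q_\mu}$ for some $\mu<\nu$. That image has rank one, and hence so does the element.
\end{proof}

\section{One-relator pro-$p$ groups}\label{sec:one}

The study of $r$ through the Magnus embedding~\eqref{eq:fox} over quotients built from
torsion-free abelian layers goes back to Romanovskii~\cite{Rom}. We use the largest such quotient.

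\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be the preimage of $G_\infty$ in $F$. Set $Q:=F/S$ and $\Lambda:=\Z_p\cg Q$. We view
$M:=S/[S,S]$ as the kernel of $\Lambda^d\to\Lambda$ in~\eqref{eq:fox}. Since $S\ne1$, the module
$M$ is non-zero and torsion-free. On the other hand, $M/\Lambda\,\partial r$ is the abelianization
of $G_\infty$, and so has no non-zero torsion-free quotient. Hence $\partial r\ne0$.

Write $\partial r=qy$, where $q\ge1$ is a power of $p$ and $y\in\Lambda^d-p\Lambda^d$. Since
$\Lambda$ is torsion-free, $y\in M$; say $y=\partial s$ with $s\in S$. By
Proposition~\ref{prop:rankone}, the image $\overline y$ of $y$ in $k\cg Q^d$ has rank one.

Suppose that $pz=\lambda y$, with $z\in M$ and $\lambda\in\Lambda$. Then
$\overline\lambda\,\overline y=0$, so $\overline\lambda$ has rank zero, and $\lambda\in p\Lambda$.
Thus $z\in\Lambda y$. This shows that $M/\Lambda y$ is torsion-free. It is a quotient of
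$M/\Lambda\,\partial r$, and is therefore zero. Hence $S$ is the normal closure of $s$. Moreover
$r\in s^q[S,S]$, and $\gen{X\mid s}=Q$ is indicable throughout.

If $q>1$, then~\eqref{it:bad} holds. If $q=1$, then we may take $s=r$. In that event $G=Q$ is
indicable throughout and $\gen{X\mid r}$ has full rank, and the rest of~\eqref{it:good} follows
from Proposition~\ref{prop:ann} and Theorem~\ref{thm:full}.

Finally, let $s$, $q$, and $S$ be any elements and subgroup as in~\eqref{it:bad}. Then $R\le S$,
and the abelianization of $S/R$ is $S/S^q[S,S]$. This is a non-trivial torsion group, so $G$ is not
indicable throughout.
\end{proof}

\begin{remarks}\label{rems:test}
The proof gives a test for case~\eqref{it:good}. Suppose that $\partial r\ne0$ in $k\cg{Q'}^d$ for
some quotient $Q'$ of $G$ that is indicable throughout. Since $G_\infty$ has trivial image in $Q'$,
we have $\partial r\ne0$ in $k\cg Q^d$. Hence $q=1$.
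\end{remarks}

\begin{proposition}\label{prop:power}
Suppose that {\normalfont Hypotheses~\ref{hyp:main}} hold and that $r=s^q$, where $q$ is a power of
$p$ and $\gen{X\mid s}$ is indicable throughout. Then some open subgroup of $G$ has a finite
presentation of full rank. In particular, $G$ is coherent and has virtual cohomological dimension at
most two.
\end{proposition}

\begin{proof}
Let $S$ be the normal closure of $s$. By the foregoing proof, $\rk_{F/S}\partial s=1$, and hence
$\rk_G\partial s=1$. Also, any element of $\Z_p\cg{F/S}$ that kills $\partial s$ is divisible by
every power of $p$, and so $S/[S,S]$ is freely generated by the class of $s$. The augmentation then
gives a homomorphism $S/R\to\Z/q\Z$ with $s\mapsto1$. Thus $s$ has order $q$ in $G$.

Choose an open normal subgroup $W\ge R$ of $F$ such that $s$ has order $q$ in $F/W$. Let
$t_1,\dots,t_m$ represent the left cosets of $W\gen s$ in $F$, so that $m=[F:W]/q$. The elements
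$t_jrt_j^{-1}$ generate $R$ as a normal subgroup of the free group $W$. Let $J$ be the Jacobian of the
resulting presentation of $W/R$.

Let $W'$ be an open normal subgroup of $F$ with $R\le W'\le W$. By Notation~\ref{not:fox}, the maps
$J_{k[W/W']}$ and $(\partial r)_{k[F/W']}$ have the same $k$-rank, namely the dimension of the image
of $R$ in $W'/W'^p[W',W']$. Now $\partial r=(1+s+\dots+s^{q-1})\,\partial s$, and the first factor has
rank $1/q$ over $F/W'$. Hence
$$\rk_{W/W'}J=[F:W]\rk_{F/W'}\partial r\ge[F:W]\Bigl(\frac1q-\bigl(1-\rk_{F/W'}\partial s\bigr)\Bigr),$$
which tends to $m$. Thus the presentation has full rank. The last assertion follows from
Section~\ref{sec:full}, since a finite extension of a finitely presented group is finitely presented.
\end{proof}

For discrete groups, Kielak and Linton~\cite{KL} obtain virtually free-by-cyclic structures from the
vanishing of the second $L^2$-Betti number. In the pro-$p$ setting, one determinant is enough, because
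freeness is detected by $H_2$.

\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
By Notation~\ref{not:fox}, $\partial r\ne0$ in $k\cg{F/F^{(n)}}^d$. The derived factors of $F$ are
torsion-free, so $F/F^{(n)}$ is indicable throughout. By Remarks~\ref{rems:test}, $\cd G\le2$, and so
$G$ is torsion-free.

Choose an open normal subgroup $V$ of $F$ such that $\partial r\ne0$ in $k[F/F^{(n)}V]^d$, and set
$W:=F^{(n-1)}V$. Then $F^{(n)}\le[W,W]\le F^{(n)}V$. Hence $Q:=F/[W,W]$ is a quotient of $G$, and some
entry $y$ of $\partial r$ is non-zero in $k\cg Q$.

The group $B:=W/[W,W]$ is open in $Q$ and is free abelian, with basis $b_1,\dots,b_e$ say. If
$g\in F-W$, then $g$ has non-trivial image in the abelianization of the free group $\gen{g,W}$, and
therefore has infinite order modulo $[W,W]$. Thus $Q$ is a torsion-free, compact, $p$-adic analytic
group. K.\,Ardakov and K.\,A.\,Brown~\cite[Theorem~C]{AB} showed that the completed group algebra over
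$k$ of any such group is a domain.

It follows that right multiplication by $y$ is an injective endomorphism of $k\cg Q$, viewed as a free
left module of finite rank over $k\cg B=k\cg{\xi_1,\dots,\xi_e}$, where $\xi_i:=b_i-1$. Its determinant
$\delta$ is then non-zero.

Let $\xi^\alpha$ be the least monomial in the support of $\delta$, where we compare the exponents of
$\xi_e$ first, then those of $\xi_{e-1}$, and so on. Choose powers $q_1=1,q_2,\dots,q_e$ of $p$ with
$q_i>\sum_{j<i}\alpha_jq_j$. Let $\phi\colon B\to\Z_p$ be the surjection given by $b_i\mapsto q_i$. It
induces the map $k\cg B\to k\cg{\Z_p}=k\cg\tau$ with $\xi_i\mapsto\tau^{q_i}$. Here $\xi^\alpha$ is sent
to a lower power of $\tau$ than any other monomial in the support of $\delta$. Hence $\phi(\delta)\ne0$.

Let $N$ be the kernel of the composite $W/R\to B\to\Z_p$, and set
$$M:=k\cg{N\backslash G}=k\cg\tau\otimes_{k\cg B}k\cg Q.$$
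This is a free $k\cg\tau$-module of finite rank, on which $y$ acts with determinant $\phi(\delta)$. Thus
$(\partial r)_M$ is injective. By~\eqref{eq:res}, $H_2(N,k)\simeq\Tor_2(M,k)$ is a quotient of
$\Ker(\partial r)_M=0$. Hence $N$ is free, and $W/R$ is the required open subgroup. The assertion about
ranks now follows from Theorem~\ref{thm:JS}.
\end{proof}

\begin{corollary}\label{cor:discrete}
Let $\Gamma$ be a finitely generated, discrete, one-relator group. For all but finitely many primes $p$,
the pro-$p$ completion of $\Gamma$ is free or virtually free-by-$\Z_p$, and is coherent.
\end{corollary}

\begin{proof}
Let $\Phi$ be the discrete free group on $X$, and let $r\in\Phi$ be the relator. We may assume that
$r\ne1$, so $r\in\Phi^{(n)}-\Phi^{(n+1)}$ for some $n\ge0$. By the discrete form of~\eqref{eq:fox},
$\partial r$ is non-zero in $\Z[\Phi/\Phi^{(n)}]^d$. It then remains non-zero modulo all but finitely many
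$p$; consider such a $p$.

Free soluble groups are residually finite $p$-groups, by K.\,W.\,Gruenberg~\cite{Gruenberg}. Hence
$\partial r\ne0$ in $k\cg{F/F^{(n)}}^d$, and $r$ is not a $p$th power modulo $F^{(n+1)}$. If $n=0$, then
$r$ belongs to a basis of $F$, and $G$ is free. Otherwise, Theorem~\ref{thm:fibre} applies. In both cases
$G$ is coherent, by Remarks~\ref{rems:test}.
\end{proof}

\begin{example}\label{ex:BG}
Let $X=\{x,y\}$, let $s:=yxy^{-1}x^{-1-p}$, and let $r:=xsx^{-1}s^{-1-p}$. The quotient
$Q':=\gen{X\mid s}=\Z_p\rtimes\Z_p$ is indicable throughout. Over the domain $k\cg{Q'}$, we have
$\partial r=(x-1)\,\partial s\ne0$. Hence $G$ is in case~\eqref{it:good}. Since $x-1$ is not a unit, $s\ne1$
in $G$. As $G$ is torsion-free and $x$ has infinite order in $Q'$, the subgroup $H:=\gen{s,x}$ of $G$ has
the form $\Z_p\rtimes\Z_p$.

Let $U$ be any open normal subgroup of $G$, of index $n$ say, and let $U_1$ be as in
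Notation~\ref{not:rad}. We compute in $G/U_1$, where all $n$th powers lie in the torsion-free abelian group
$U/U_1$. Conjugation by $x^n$ both fixes $s^n$ and raises it to the power $(1+p)^n$, so $s^n=1$. Next,
$(sx^{1+p})^nx^{-(1+p)n}$ lies both in the finite group $\gen s$ and in $U/U_1$, and so is trivial. Thus
$yx^ny^{-1}=x^{(1+p)n}$. Since $y^n$ commutes with $x^n$, it follows that $x^n=1$.

Hence the kernel of every homomorphism $U\to\Z_p$ contains an open subgroup of $H$, and is not free. Thus
$G$ is not virtually free-by-$\Z_p$.
\end{example}

\section{Universality and non-coherence phenomena}\label{sec:ex}

\begin{notation}
In this section, $k$ is any field. By a \textit{finitely generated, complete, local $k$-algebra} we mean the
quotient of $k\series Z$, for a finite set $Z$, by a proper closed ideal. Relations are series with zero
constant term, and $(\rho_1,\dots,\rho_m)$ denotes the closed ideal that they generate. Matrix units are
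written $e_{ij}$.

For two such algebras $C$ and $D$, we write $C\preceq D$ if there exist $N\ge1$ and homomorphisms
$\iota\colon C\to D$ and $\pi\colon D\to\mathrm M_N(C)$ such that $\pi\iota(c)=c\,e_{11}$ for all $c$ in the
maximal ideal of $C$. It is enough to check this equation on generators. The relation $\preceq$ is transitive.
For every $c\in C$, the $(1,1)$ entry of $\pi\iota(c)$ is $c$, so $\iota$ is injective.
\end{notation}

The idea of the next proof is to impose a monomial relation that nearly overlaps itself in $m$ different ways.
Each overlap then yields one prescribed relation. The monomial is a perturbed form of the words of
A.\,I.\,Zimin~\cite{Zimin}.

\begin{proposition}\label{prop:zimin}
If $C=k\series Z/(\rho_1,\dots,\rho_m)$ with $m\ge1$, then $C\preceq k\series{a,b}/(f)$ for some $f$. If the
$\rho_i$ have integer coefficients, then $f$ can be taken in $\Z\series{a,b}$, independently of $k$.
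\end{proposition}

\begin{proof}
We first allow any finite number of variables. Take new letters $t$, $u_i$, $v_i$, for $1\le i\le m$. Define
words by $\ell_0=\ell'_0:=1$ and
$$\ell_i:=\ell_{i-1}u_i\ell'_{i-1},\qquad\ell'_i:=\ell_{i-1}v_i\ell'_{i-1},\qquad w:=\ell_m\ell'_m.$$
For $1\le i\le m$, the word $w$ begins with $\ell_i$ and ends with $\ell'_i$; write
$w=\ell_i\beta_i=\alpha_i\ell'_i$. Let $w'$ be $w$ without its last letter, and let $w''$ be $w$ without its
first letter. Since $\alpha_i\ell_{i-1}$ is a proper prefix of $w$, and $\ell'_{i-1}\beta_i$ is a proper suffix,
there are words $\sigma_i$, $\tau_i$ with
$$w'=\alpha_i\ell_{i-1}\sigma_i,\qquad w''=\tau_i\ell'_{i-1}\beta_i.$$
Let $\rho_i^\sharp$ be obtained from $\rho_i$ by inserting $w''tw'$ between each two adjacent letters of each
monomial. Let $D$ be the quotient of the power-series ring on $Z$ and the new letters by the relations
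\begin{equation}\label{eq:D}
w=0,\qquad v_i-u_i=\sigma_i\rho_i^\sharp\tau_i\quad(1\le i\le m).
\end{equation}
Every monomial of $\rho_i^\sharp$ involves a letter of $Z$. Hence the substitution
$v_i\mapsto v_i-u_i-\sigma_i\rho_i^\sharp\tau_i$, fixing the other letters, has unitriangular linear part. It
is therefore an automorphism of the power-series ring, even over $\Z$ if the $\rho_i$ have integer
coefficients. The last $m$ relations in~\eqref{eq:D} thus merely eliminate the $v_i$, and $D$ is a one-relator
quotient of a power-series ring.

In $D$, we have
$$w'\rho_i^\sharp w''=\alpha_i\ell_{i-1}(v_i-u_i)\ell'_{i-1}\beta_i
=\alpha_i\ell'_i\beta_i-\alpha_i\ell_i\beta_i=w\beta_i-\alpha_iw=0.$$
The substitution $z\mapsto w'zw''t$, for $z\in Z$, carries $\rho_i$ to $w'\rho_i^\sharp w''t$. It therefore
defines a homomorphism $\iota\colon C\to D$.

To construct $\pi$, take a directed cycle with vertices $1,\dots,N$, where $N:=2|w|$. Label its edges so that,
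starting at the vertex $1$, they spell $w'\,{*}\,w''\,t$. We identify each edge $i\to j$ with $e_{ij}$, and write
$e_*$ for the edge labelled $*$. Let $\pi$ send both $u_i$ and $v_i$ to the sum of all the edges labelled $u_i$
or $v_i$. Let it send $t$ to the edge labelled $t$, and each $z\in Z$ to $z\,e_*$. Every path of length $N$ uses
$e_*$, so $\pi$ extends continuously to power series.

A path that avoids the labels $*$ and $t$ has length less than $|w|$, and so $\pi(w)=0$. Also
$e_*\,\pi(w''tw')\,e_*=e_*$, and so $\pi(\rho_i^\sharp)=\rho_i\,e_*=0$. Hence $\pi$ respects~\eqref{eq:D}.
Finally, $\pi(w'zw''t)=z\,e_{11}$. Thus $C\preceq D$.

It remains to pass to two variables. Write $D=k\series{y_1,\dots,y_n}/(g)$. Set $w_i:=a^{n+1}ba^ib$ and
$f:=g(w_1,\dots,w_n)$. Then $y_i\mapsto w_i$ defines a homomorphism $D\to k\series{a,b}/(f)$. Take $n$ directed
cycles that meet only at the vertex $1$, the $i$th spelling $w_i$ from that vertex. Give the first edge of the
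$i$th cycle the weight $y_i$, and all other edges the weight $1$. Send $a$ and $b$ to the weighted sums of the
edges that carry those labels. As before, this extends continuously to power series. A path spelling $a^{n+1}$
must start at the vertex $1$, so the only path spelling $w_i$ is the $i$th cycle. Hence $w_i\mapsto y_ie_{11}$ and
$f\mapsto g\,e_{11}=0$. Thus $D\preceq k\series{a,b}/(f)$.
\end{proof}

The algebra in the next lemma is a homogenized form of the ring with the relation $ba=1$, and the proof adapts the
matrix units found in that ring by N.\,Jacobson~\cite{Jacobson}.

\begin{lemma}\label{lem:univ}
Every finitely generated, complete, local $k$-algebra $C$ embeds in
$T:=k\series{a,b}/(baa-aba,\ bba-bab)$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the ring of lower triangular matrices $(\lambda_{ij})_{i,j\ge0}$ over $k$ with constant
diagonal. Refine the powers of the maximal ideal of $C$ to a chain with one-dimensional factors, and choose a
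topological basis adapted to it. Left multiplication then embeds $C$ in $\mathcal T$; if $C$ is finite-dimensional,
we extend the matrices by scalars along the diagonal. It thus suffices to embed $\mathcal T$ in $T$.

In $T$, the element $\epsilon:=ba$ is central, and $e:=ba-ab$ satisfies $ea=be=0$ and $e^2=\epsilon e$. Hence
$e\,b^ja^{j'}e=\delta_{jj'}\epsilon^{j+1}e$. For $i>j\ge0$, set
$$E_{ij}:=\epsilon^{\,i^2-j^2-j-1}a^ie\,b^j;$$
the exponent is non-negative. Then $E_{ij}E_{j'l}=\delta_{jj'}E_{il}$, and $E_{ij}$ lies in the $i$th power of the
maximal ideal. Therefore $(\lambda_{ij})\mapsto\lambda_{00}+\sum_{i>j}\lambda_{ij}E_{ij}$ is a homomorphism
$\mathcal T\to T$.

To see that it is injective, let $T$ act on $\prod_{i\ge0}k\cg\tau v_i$ by
$$av_i=v_{i+1},\qquad bv_{i+1}=\tau v_i,\qquad bv_0=0.$$
If $\tau^nv_i$ is given degree $2n+i$, then $a$ and $b$ raise degrees by one, so all power series act. The two
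relations hold because $ba$ acts as $\tau$. Now $E_{ij}v_l=\delta_{jl}\tau^{i^2-j^2}v_i$, and so each $\lambda_{ij}$
can be read from the action.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
For the first assertion, apply Proposition~\ref{prop:zimin} to the algebra $T$ of Lemma~\ref{lem:univ}.

For the second, apply it to $C:=k\series{x,y,z}/(zx-xz,\ zy)$, obtaining $C\preceq D:=k\series{a,b}/(f')$. The
rewriting rules $zx\to xz$ and $zy\to0$ are homogeneous and have no overlaps. Hence the words $uz^j$, with $u$ a word
in $x$ and $y$, form a topological basis of $C$. The product $z\cdot uz^j$ is $uz^{j+1}$ if $u$ is a power of $x$, and is
zero otherwise. The right annihilator $\mathfrak n$ of $z$ therefore consists of the series supported on basis words
that involve $y$. Setting $z=0$ shows that the elements $x^ny$, $n\ge0$, are linearly independent modulo
$\mathfrak n\mathfrak m$, where $\mathfrak m$ is the maximal ideal. Hence $\mathfrak n$ is not finitely generated.

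Suppose that $D$ is right coherent. Then the right annihilator of $\iota(z)$ has finitely many generators $g_j$. Since
$z\,e_{11}\pi(g_j)=0$, the entries in the first rows of the $\pi(g_j)$ lie in $\mathfrak n$. If $c\in\mathfrak n$, then
$\iota(c)=\sum_jg_jh_j$ for some $h_j\in D$, and $c$ is the $(1,1)$ entry of $\sum_j\pi(g_j)\pi(h_j)$. Those finitely many
entries then generate $\mathfrak n$, which is a contradiction.
\end{proof}

\end{document}
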